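\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbf A}
\newcommand{\BB}{\mathbf B}
\newcommand{\BL}{\mathbf L}
\newcommand{\BS}{\mathbf S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\de}{\,\mathrm d}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
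\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cond}{Condition}
\newtheorem*{convention}{Convention}

\begin{document}

\title[Systems with multiple eigenvalues]{The gauge transform for multiple eigenvalues --- Gaps and density of states of Dirac operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For periodic elliptic systems whose principal symbol has simple eigenvalues, the gauge transform shows that the spectrum has finitely many gaps and that the density of states has a complete asymptotic expansion. This leaves out Dirac operators in dimension three and higher. We prove both results for systems of order $\alpha$ with eigenvalues of any multiplicity. The perturbation may have any order below $\alpha$, provided that it splits these eigenvalues by an amount of order less than $\alpha-1$. In particular, the Dirac operator with smooth periodic electric, magnetic and scalar potentials has the Bethe--Sommerfeld property in every dimension $d\ge2$. The expansion also holds for almost periodic coefficients. The threshold $\alpha-1$ is sharp: at this order each conclusion can fail, even for Dirac operators.
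\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multiple eigenvalues and the gauge transform}

Two results describe the high energy spectrum of a scalar operator $(-\Delta)^{\alpha/2}+B$ in $\R^d$, $d\ge2$, where $B$ has order $\beta<\alpha$.
\begin{enumerate}
\item If $B$ is periodic, the spectrum contains a semi-axis. This \emph{Bethe--Sommerfeld property} was proved for Schr\"odinger operators by Parnovski \cite{Par08}, after partial results such as \cite{DT82,Skr85,HM98}, and for all $\beta<\alpha$ by Parnovski and Sobolev \cite{PS10}.
\item If $B$ is periodic or generic almost periodic, the integrated density of states has a complete asymptotic expansion \cite{PS12,MPS14}.
\end{enumerate}
Semiclassical versions are due to Ivrii \cite{Ivr18,Ivr19}. Lagac\'e, Morozov, Parnovski, Pfirsch and Shterenberg \cite{LMPPS} extended both results to systems whose principal symbol has \emph{simple} eigenvalues $a_j|\xi|^\alpha$; for the density of states see also \cite[\S3.1]{Ivr18}. Their theorems apply to the two-dimensional Dirac operator. From dimension three onwards, the eigenvalues $\pm|\xi|$ of the Dirac symbol are multiple.

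The difficulty is the following. A gauge transform conjugates the operator by $\exp(i\Psi)$, and replaces the non-resonant part of the perturbation $\BB$ by commutators such as $[\BB,\Psi]$. Inside an eigenspace of the principal symbol, $\Psi$ has order $\beta-\alpha+1$. For scalar symbols a commutator gains one order, so that the new perturbation is smaller than the old one. For matrices there is no such gain, and the scheme breaks down when $\beta\ge\alpha-1$. For Dirac operators this already happens for bounded potentials.

We show that what matters is the order of the \emph{splitting} of the multiple eigenvalues, rather than the order of $\BB$. Both results hold if the splitting has order less than $\alpha-1$, and both can fail if it has order $\alpha-1$.

\subsection{Results for Dirac operators and elliptic systems}

Let $\gamma_1,\dots,\gamma_d,\Gamma$ be anticommuting Hermitian matrices of size $m=2^{\lceil d/2\rceil}$ with square $\Id$. The Dirac operator of mass $M\in\R$ is
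\[
\BA_{d,M}=-i(\gamma_1\partial_1+\dots+\gamma_d\partial_d)+M\Gamma .
\]
We consider the perturbations
\begin{equation}\label{eq:pert}
\BB=B_{\Id}\Id+B_\Gamma\Gamma+\sum_{j=1}^dB_j\gamma_j+\BB',
\end{equation}
where $B_{\Id},B_\Gamma,B_j$ are symmetric scalar pseudo-differential operators of order $\beta<1$, and $\BB'$ is any symmetric matrix operator of negative order. They include all smooth electric, scalar and magnetic potentials, of any size. The symbol classes are defined in Section \ref{sec:systems}.

\begin{thm}\label{thm:diracbs}
Let $d\ge2$ and let $\BB$ be a periodic operator of the form \eqref{eq:pert}. Then the spectrum of $\BA_{d,M}+\BB$ contains $(-\infty,-\lambda_0]\cup[\lambda_0,\infty)$ for some $\lambda_0$. More precisely, for every $\varsigma>0$ and all large $|\lambda|$, the interval with centre $\lambda$ and radius $|\lambda|^{(1-d)/2-\varsigma}$ lies in a single band.
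\end{thm}

We write $N^+(\lambda)$ and $N^-(\lambda)$ for the density of states of the intervals $[0,\lambda)$ and $(-\lambda,0]$.

\begin{thm}\label{thm:diracids}
Let $d\ge2$ and let $\BB$ be an operator of the form \eqref{eq:pert} with a classical symbol. Suppose that $\BB$ is periodic, or has finitely many frequencies, or more generally satisfies Condition \ref{cond}. Then there are a discrete set $\mathcal L\subset[0,\infty)$ and constants $C^\pm_\iota$, $C^\pm_{\log}$ such that, for every $K$,
\[
N^\pm(\lambda;\BA_{d,M}+\BB)=\sum_{\iota\in\mathcal L,\ \iota<d+K}C_\iota^\pm\lambda^{d-\iota}+C^\pm_{\log}\log\lambda+O(\lambda^{-K})
\]
as $\lambda\to\infty$.
\end{thm}

For $d\ge3$, the Bethe--Sommerfeld property and the complete expansion are obtained in \cite{LMPPS} only for perturbations which become diagonal when the free operator is diagonalised. For perturbations \eqref{eq:pert} with $\BB'=0$ and $0\le\beta\le1/2$, that paper gives an expansion with remainder $O(\lambda^{d-2+2\beta})$; see \cite[Theorem 1.2 and \S12]{LMPPS}. For $d=2$, Theorem \ref{thm:diracids} removes the discreteness condition on the frequencies from \cite[Theorem 1.1]{LMPPS}, and shows that at most one logarithmic term occurs.

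The general versions of these statements are Theorems \ref{thm:ids} and \ref{thm:bs}. They also cover matrix Schr\"odinger operators, Pauli operators, and the Weyl operator in $\R^3$. The bound for the band overlap in Theorem \ref{thm:bs} is, up to $\varsigma$, the one known for the \emph{unperturbed} operator and a general lattice \cite{PS01}. To our knowledge it is new even for scalar operators in high dimension.

One would like to remove the structural assumption \eqref{eq:pert}, which is void when $d=2$. This is impossible.

\begin{thm}\label{thm:counter}
In each of the following cases there is a symmetric periodic operator $\BB$ of order $0$, with a classical symbol, that has the stated property.
\begin{enumerate}
\item For every $d\ge3$: the function $N^+(\lambda;\BA_{d,M}+\BB)$ does not agree up to $o(1)$ with any finite linear combination of functions $\lambda^a\log^q\lambda$.
\item For every even $d\ge6$: the spectrum of $\BA_{d,M}+\BB$ is contained in $\{\pm\sqrt{2\pi l}:l\in\N\}$.
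\end{enumerate}
\end{thm}

For general systems both failures occur already for $2\times2$ matrices in the plane (Theorem \ref{thm:sharp}). We do not decide whether the Bethe--Sommerfeld property holds for \emph{all} perturbations of order less than one of the Dirac operator when $d$ is odd or $d=4$. In particular, the case of an arbitrary Hermitian $4\times4$ potential in $\R^3$ is not settled here.

\subsection{Method and plan of the paper}

\subsubsection*{Plan of Part I}
Section \ref{sec:systems} contains the definitions. In Section \ref{sec:gt} we apply a weak and then a strong gauge transform, in the terminology of \cite{LMPPS}. The new point is that operators which are scalar to leading order in each eigenspace form a Lie algebra in which the strong transform can be iterated. The outcome is an operator which almost conserves momentum. The only geometric input is a bound on the size of resonant classes, of the kind used in \cite{Par08,PS10}.

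In Section \ref{sec:local} we show that the localised spectral measures of this operator are smooth. That conservation of momentum can replace an explicit study of the resonant zones is an idea of Ivrii \cite{Ivr18}, who uses propagation of singularities. We use a complex shift of the momentum, which is insensitive to multiplicities.

\subsubsection*{Plan of Part II}
In Section \ref{sec:ids} we deduce the expansion of the density of states from that of its smoothed version. In Section \ref{sec:bs} we prove the Bethe--Sommerfeld property by finding a non-zero Fourier coefficient of the counting function of the fibres. This criterion goes back to Dahlberg and Trubowitz \cite{DT82}, and was used in \cite{HM98,PS01} under restrictions on the dimension. We avoid such restrictions by taking the coefficient at a long period that points in a non-resonant direction; compare the off-diagonal asymptotics of \cite{PS16}. No volume estimates for intersections of translated energy shells are needed. Section \ref{sec:dirac} treats Dirac operators and the counterexamples.

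\section*{\textsc{Part I : Reduction to a resonant operator}}

\section{Almost periodic systems}\label{sec:systems}

\subsection{Symbols and the density of states}

Throughout, $d\ge2$, $\ang\xi=1+|\xi|$ and $\hat\xi=\xi/|\xi|$. Let $\Theta\subset\R^d$ be a countable symmetric set containing $0$. We write $\Theta^l$ for the set of sums of $l$ of its elements, and $Z(\Theta)$ for the group that it generates. The class $\BS^\beta$ consists of the $m\times m$ matrix symbols $\bb(x,\xi)=\sum_{\theta\in\Theta}\bb_\theta(\xi)e^{i\theta\cdot x}$ such that
\[
\sum_\theta\ang\theta^l\sup_\xi\ang\xi^{|\nu|-\beta}|\partial^\nu\bb_\theta(\xi)|<\infty\qquad\text{for all } l,\nu .
\]
Some regularity in $\xi$ is indispensable, as the symbol $\lfloor|\xi|\rfloor$ shows. We call $\bb$ \emph{classical} if there are orders $\beta\ge\beta_0>\beta_1>\dots\to-\infty$ and symbols $\bb^{(i)}\in\BS^{\beta_i}$, homogeneous of degree $\beta_i$ for $|\xi|\ge1$, with $\bb-\sum_{i<l}\bb^{(i)}\in\BS^{\beta_l}$ for every $l$.

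We describe an operator $X$ by its matrix elements $X(\xi',\xi)\in\C^{m\times m}$ between plane waves, where $\xi'-\xi\in Z(\Theta)$. They define the \emph{fibres} $X(k)$, acting in $\ell^2(k+Z(\Theta);\C^m)$. We use the Weyl quantisation
\[
\Op(\bb)(\xi+\theta/2,\xi-\theta/2)=\bb_\theta(\xi),
\]
so that symmetric operators have Hermitian symbols, and $\|\Op(\bb)\|\le\sum_\theta\sup|\bb_\theta|$. A function of $\xi$ is identified with the corresponding multiplier. We say that $X$ \emph{lives in} $\Omega\subset\R^d$ if $X=\one_\Omega X\one_\Omega$.

The bounded operators with measurable matrix elements form a von Neumann algebra with the semifinite trace
\begin{equation}\label{eq:trace}
\Tr X=(2\pi)^{-d}\int_{\R^d}\tr X(\xi,\xi)\de\xi .
\end{equation}
This is the trace per unit volume of \cite{CMS73,Shu79}, written in the Fourier variable. The \emph{density of states measure} of a self-adjoint operator $X$ is $N(J;X)=\Tr\one_J(X)$. If $J$ is a compact interval, $J_t$ is its closed $t$-neighbourhood, and $X'$ is self-adjoint with $\|X'-X\|\le t$, then
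\begin{equation}\label{eq:mono}
N(J;X)\le N(J_t;X'),
\end{equation}
because the ranges of $\one_J(X)$ and $1-\one_{J_t}(X')$ intersect trivially; cf.\ \cite[\S4]{LMPPS}.

\subsection{Weakly split systems}

By a \emph{system of order $\alpha>0$} we mean an operator $\BA=\Op(\ba)$ with Hermitian symbol $\ba=\ba_0+\bb$ of the following form. The symbol $\bb$ belongs to $\BS^\beta$ with $0\le\beta<\alpha$. The function $\ba_0(\xi)$ is Hermitian and continuous, and
\[
\ba_0(\xi)=|\xi|^\alpha\sum_{j=1}^na_j\Pi_j(\xi)\qquad\text{for }|\xi|\ge1 .
\]
Here $a_1>\dots>a_n$ are non-zero. The $\Pi_j$ are orthogonal projections of rank $m_j\ge1$ with sum $\Id$, smooth and positively homogeneous of degree $0$ on $\R^d\setminus\{0\}$. Their ranges need not be trivial bundles. Such an operator is self-adjoint on the domain of $\ang\xi^\alpha$, and $N(J;\BA)$ is finite for bounded $J$.

For large $|\xi|$ the eigenvalues of $\ba(x,\xi)$ form $n$ \emph{clusters}. The $j$th one consists of $m_j$ eigenvalues of size $a_j|\xi|^\alpha+O(|\xi|^\beta)$.

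\begin{defi}\label{def:split}
The system $\BA$ is \emph{weakly split} if for some $\delta>0$ every cluster has diameter $O(|\xi|^{\alpha-1-2\delta})$, uniformly in $x$.
\end{defi}

This holds automatically if all $m_j=1$, or if $\beta<\alpha-1$. We need one assumption on the frequencies.

\begin{cond}\label{cond}
For all $Q\in\N$ and $\kappa>0$, and all sufficiently large $\rho$, there is a finite symmetric set $\tilde\Theta\subset\Theta\cap\{|\theta|\le\rho^\kappa\}$ containing $0$ such that
\[
\sum_{\theta\notin\tilde\Theta}\ang\theta^\beta\sup_\xi\ang\xi^{-\beta}|\bb_\theta(\xi)|\le\rho^{-Q},
\]
and $|\theta_1\wedge\dots\wedge\theta_l|\ge\rho^{-\kappa}$ whenever $\theta_1,\dots,\theta_l\in\tilde\Theta^Q$ are linearly independent.
\end{cond}

The condition holds when $\Theta$ is a lattice or any finite set. In general it follows from the approximation and Diophantine conditions of \cite[\S7.2]{LMPPS}.

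\subsection{Periodic systems}

The system is \emph{periodic} with lattice of periods $\Lambda$ if $\Theta=\{\theta:\theta\cdot\Lambda\subset2\pi\Z\}$. The fibres then have compact resolvents, and their eigenvalues can be labelled in non-decreasing order by continuous functions of $k\in\R^d$. The ranges of these functions are the \emph{bands}, and their union is the spectrum. Skriganov's \emph{overlap function} $\zeta(\lambda;\BA)$ is the supremum of those $t$ for which $[\lambda-t,\lambda+t]$ lies in one band. It is set to zero outside the spectrum. See \cite[\S9]{LMPPS}.

\section{The gauge transform}\label{sec:gt}

In Sections \ref{sec:gt}--\ref{sec:bs}, $\BA$ is a weakly split system that satisfies Condition \ref{cond}. We may assume that $2\delta\le\min(1,\alpha-\beta)$.

\subsection{Tame and almost scalar operators}

To study energies of size $\lambda$ we put
\[
h=\lambda^{-1/\alpha},\qquad p=h\xi,\qquad H=h^\alpha\BA,\qquad H_0=|p|^\alpha\sum_ja_j\Pi_j(p).
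\]
From now on, symbols and sets of momenta are expressed in the variable $p$. We use the scales
\[
\eps=h^\delta,\qquad L=h^{-\kappa},\qquad r=L^{-d-3},\qquad\eta=r^{d+1}.
\]

\begin{convention}
The parameters are chosen in this order: an accuracy $K\in\N$; an integer $Q>K$, large in terms of $K$; a small $\kappa>0$; and finally a small $h$. The set $\tilde\Theta$ is given by Condition \ref{cond} with $\rho=1/h$. Exponents denoted by $C$, $C_\nu$, $C_l$ never depend on $Q$, $\kappa$ or $h$. Constants implied by $O$ and $\ll$ may depend on everything except $h$. Each argument involves finitely many exponents $C$, and $\kappa$ is so small that $L^C\le\eps^{1/8}$ for all of them.
\end{convention}

Let $\Omega_i=\{2^{-i}c_0\le|p|\le2^i/c_0\}$, where $c_0$ is so small that $|a_j||p|^\alpha\notin[1/8,8]$ for all $j$ and all $p\notin\Omega_0$. Fix smooth functions $0\le\chi_i\le1$, equal to $1$ near $\Omega_i$ and supported in the interior of $\Omega_{i+1}$.

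\begin{defi}
An $h$-dependent operator $X$, or its symbol, is \emph{tame} if its Fourier coefficients $x_\theta(p)$ vanish unless $\theta\in\tilde\Theta^C$, are supported in a fixed compact subset of $\R^d\setminus\{0\}$, and satisfy $|\partial^\nu x_\theta|\ll L^{C_\nu}$ for all $\nu$. It is \emph{almost scalar} if it commutes with all $\Pi_j$ and
\[
X=\sum_j\Pi_jS_j\Pi_j+hX',
\]
where $X'$ is tame and the $S_j$ are tame with scalar symbols.
\end{defi}

Only finitely many frequency sets $\tilde\Theta^C$ will occur, and $Q$ is taken larger than all these exponents.

\begin{lem}\label{lem:calc}
\textup{(a)} Tame operators have norm $O(L^C)$. If $X$ is tame, and $X'$ is either tame or a fixed smooth function of $p\neq0$, then $XX'$ and $X'X$ are tame. Their symbols differ from the pointwise products by $h$ times a tame symbol.

\textup{(b)} If $X$ and $X'$ are almost scalar, then so is $h^{-1}[X,X']$.
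\end{lem}

\begin{proof}
Distinct points of $\tilde\Theta$ are at distance at least $L^{-1}$, so that $\#\tilde\Theta\ll L^{2d}$. Part (a) now follows from Taylor's formula and the identity
\[
(XX')_\theta(p)=\sum_{\theta'+\theta''=\theta}x_{\theta'}(p+h\theta''/2)\,x'_{\theta''}(p-h\theta'/2).
\]
In particular, if $S$ is tame and scalar, then $h^{-1}[S,X']$ is tame, and it is scalar if $X'$ is. For (b), write $\Pi=\Pi_j$. For scalar $S,S'$ we have
\[
[\Pi S\Pi,\Pi S'\Pi]=\Pi\big([S,S']-[\Pi,S][S',\Pi]+[\Pi,S'][S,\Pi]\big)\Pi ,
\]
and the last two terms are $h^2$ times tame operators. If $Y,Y'$ are tame and commute with $\Pi$, the same is true of $[\Pi S\Pi,hY]=h\Pi[S,Y]\Pi$ and of $[hY,hY']$.
\end{proof}

We write $X\simeq X'$ if $\|U^*XU-X'\|\ll h^{K+1}$, where $U$ is a finite product of operators $e^{iG}$ with $hG$ tame, symmetric and living in $\Omega_5$. With $\ad X=i[X,G]$, Taylor's formula gives
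\begin{equation}\label{eq:lie}
\Big\|e^{-iG}Xe^{iG}-\sum_{s<s_0}\frac{\ad^sX}{s!}\Big\|\le\frac{\|\ad^{s_0}X\|}{s_0!}.
\end{equation}
In our applications $\|\ad^sX\|\ll\eps^sL^{C_s}$, and we truncate at a fixed $s_0\ge1+(K+1)/\delta$.

A symmetric operator $W$ is called \emph{remote from} $\Omega_i$ if $W\one_{\Omega_i}=0$ and $\|W\ang p^{-\alpha}\|=o(1)$. Such an operator commutes with $e^{iG}$ whenever $G$ lives in $\Omega_i$.

\subsection{The weak transform}

This is the only step that uses Definition \ref{def:split}.

\begin{prop}\label{prop:weak}
We have $H\simeq H_0+\eps V+W$, where $V$ is symmetric and almost scalar, and $W$ is remote from $\Omega_3$.
\end{prop}

\begin{proof}
Write $h^\alpha\Op(\bb)=\tilde B+T$, where $\tilde B$ contains the frequencies in $\tilde\Theta$. By Condition \ref{cond}, $\|T\chi_5\|\ll h^Q$, so we may replace $T$ by $(1-\chi_5)T(1-\chi_5)$. Hence
\[
H\simeq H_0+\eps^2V_2+W,\qquad\eps^2V_2=\chi_5\tilde B\chi_5,
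\]
with $V_2$ tame and $W$ remote from $\Omega_5$.

Let $X^{\mathcal C}=X-\sum_j\Pi_jX\Pi_j$ denote the part of $X$ that couples different eigenspaces. Suppose that we have reached $H_0+\eps^2Y+\eps^lV_l+W$, with $Y$ and $V_l$ tame and symmetric; initially $l=2$ and $Y=0$. Define $G$ by its matrix elements,
\[
G(p',p)=i\eps^l\chi_4(p')\chi_4(p)\sum_{j'\ne j}\frac{\Pi_{j'}(p')V_l(p',p)\Pi_j(p)}{a_{j'}|p'|^\alpha-a_j|p|^\alpha}.
\]
The denominators stay away from zero, since $|p'-p|\ll hL$. Thus $\eps^{-l}G$ is tame and symmetric, and $i[H_0,G]=-\eps^l\chi_4V_l^{\mathcal C}\chi_4$. By \eqref{eq:lie}, conjugation by $e^{iG}$ gives an operator of the same form, with $l+1$ in place of $l$ and with $\eps^{l-2}(V_l-\chi_4V_l^{\mathcal C}\chi_4)$ added to $Y$. After finitely many steps,
\[
H\simeq H_0+\eps^2Y+W,
\]
and the symbol of $Y^{\mathcal C}$ vanishes near $\Omega_4$.

We now follow the eigenvalues of the symbols. By Lemma \ref{lem:calc}(a), the symbol of the sum in \eqref{eq:lie} differs by $O(h\eps^2L^C)$ from the same sum formed with pointwise matrix products. Up to $O(h^{K+1})$, the latter is a unitary conjugate of the symbol of $X$. Let $y$ be the symbol of $Y$. It follows that for $p\in\Omega_4$ the eigenvalues of $H_0(p)+\eps^2y(x,p)$ are within $O(h\eps^2L^C)$ of those of $h^\alpha\ba(x,p/h)$. The clusters of the latter matrix have diameter $O(h\eps^2)$. Since $y=\sum_j\Pi_jy\Pi_j+O(hL^C)$ on $\Omega_4$, we conclude that
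\[
e:=\chi_3^2\Big(y-\sum_js_j\Pi_j\Big)=O(hL^C),\qquad\text{where } s_j=m_j^{-1}\tr(\Pi_jy).
\]
The Fourier coefficients $e_\theta$ are mean values, so they obey the same bound. The symbol $e$ is tame. The interpolation inequality $\|\nabla^lf\|_\infty\ll\|f\|_\infty^{1-l/s}\|\nabla^sf\|_\infty^{l/s}$, with $s\ge l/\delta$, therefore gives $|\nabla^le_\theta|\ll h^{1-\delta}L^{C_l}$. In other words, $\eps e$ is $h$ times a tame symbol.

Hence $V=\eps\chi_3Y\chi_3$, which commutes with all $\Pi_j$, is almost scalar. We add $\eps^2(Y-\chi_3Y\chi_3)$ to $W$.
\end{proof}

\subsection{The strong transform}

A tame operator $Z$ is \emph{resonant} if $z_\theta(p)=0$ whenever $\theta\ne0$ and $|\hat\theta\cdot p|\ge\eta/4$.

\begin{prop}\label{prop:strong}
We have $H\simeq H_0+\eps Z+W$, where $Z$ is symmetric, almost scalar, resonant and lives in $\Omega_2$, and $W$ is remote from $\Omega_1$.
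\end{prop}

\begin{proof}
Let $\psi$ be a smooth, real, even function with $\psi(t)=0$ for $|t|\le1/8$ and $\psi(t)=1$ for $|t|\ge1/4$. Put $\psi_0=0$ and $\psi_\theta(p)=\chi_2(p)\psi(\hat\theta\cdot p/\eta)$ for $\theta\in\tilde\Theta^Q\setminus\{0\}$. With $p_\pm=p\pm h\theta/2$ we have
\[
|p_+|^\alpha-|p_-|^\alpha=h(\theta\cdot p)w_\theta(p),\qquad w_\theta=\alpha\int_0^1\big(t|p_+|^2+(1-t)|p_-|^2\big)^{\alpha/2-1}\de t .
\]
On the support of $\psi_\theta$ we have $w_\theta\gg1$ and $|\theta\cdot p|\ge\eta/(8L)$.

Suppose that we have reached $H_0+\eps Z+\eps^lV_l+W$, with $Z$ and $V_l$ symmetric and almost scalar. Proposition \ref{prop:weak} is the case $l=1$, $Z=0$. Let $v_\theta$ be the Fourier coefficients of $V_l$. Define $V_l^{\mathcal{NR}}$ and $\Psi'$ by the Fourier coefficients
\[
\psi_\theta v_\theta\qquad\text{and}\qquad\frac{i\psi_\theta v_\theta}{(\theta\cdot p)w_\theta}
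\]
respectively, both zero for $\theta=0$, and put $\Psi=\sum_ja_j^{-1}\Pi_j\Psi'$. Multiplying matrix elements by scalars commutes with multiplication by $\Pi_j$ on either side. Hence $V_l^{\mathcal{NR}}$ and $\Psi$ are almost scalar. They are symmetric and live in $\Omega_3$, and
\[
ih^{-1}[H_0,\Psi]=-V_l^{\mathcal{NR}}.
\]
We apply \eqref{eq:lie} with $G=\eps^l\Psi/h$. By Lemma \ref{lem:calc}(b), $\eps^{-l}\ad$ preserves the class of almost scalar operators. We therefore obtain the same form with $l+1$ in place of $l$ and with $\eps^{l-1}(V_l-V_l^{\mathcal{NR}})$ added to $Z$. After finitely many steps $\eps^lV_l$ is negligible. Finally we replace $Z$ by the resonant operator $\chi_1Z\chi_1$, and absorb the difference in $W$.
\end{proof}

\subsection{Resonant classes and the model operator}

For $\theta\in\tilde\Theta^Q\setminus\{0\}$, a \emph{move in the direction $\theta$} joins two points of the slab $\{|\hat\theta\cdot p|<\eta\}$ whose difference is a real multiple of $\theta$. Two points are in the same \emph{class} if a finite chain of moves joins them. The \emph{saturation} of a set is the union of the classes that meet it. The saturation of an open set is open.

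\begin{lem}\label{lem:class}
Every class has diameter at most $r$.
\end{lem}

\begin{proof}
Let $D_l$ be the supremum of the distances between the ends of chains whose directions span a space of dimension at most $l$. Thus $D_0=0$. Take a chain from $p$ to $p'$ whose directions span a space $\mathfrak V$ of dimension $l$. Let $\theta_1,\dots,\theta_l$ be the directions of those moves which enlarge the span. Each of these moves starts within $D_{l-1}$ of $p$, so that $|\hat\theta_i\cdot p|\le D_{l-1}+\eta$. Since $|\hat\theta_1\wedge\dots\wedge\hat\theta_l|\gg L^{-d-1}$, the projection of $p$ to $\mathfrak V$ has length $O(L^{d+1}(D_{l-1}+\eta))$.

Reversing the chain gives the same bound for $p'$, and $p-p'\in\mathfrak V$. Hence $D_l+\eta\le r^{-1}(D_{l-1}+\eta)$ for small $h$, and $D_d\le r^{-d}\eta=r$.
\end{proof}

The \emph{model operator} is
\[
H'=H_0+\eps Z .
\]
It commutes with all $\Pi_j$. On the range of $\Pi_j$ it has the sign of $a_j$, because $Z$ lives in $\Omega_2$. Let $\Sigma\subset\Omega_1$ be the saturation of the open $r$-neighbourhood of $\Omega_0$.

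\begin{prop}\label{prop:model}
The projection $\one_{[1/4,4]}(H')$ lives in $\Sigma$. Moreover:
\begin{enumerate}
\item[(a)] $N(J;H)\le N(J_{h^K};H')$ and $N(J;H')\le N(J_{h^K};H)$ for all compact intervals $J\subset[1/3,3]$;
\item[(b)] $\|(1-\chi_5)f(H)\|\ll h^K\|f\|_{C^2}$ for $f\in C_0^\infty(1/3,3)$;
\item[(c)] if $\BA$ is periodic and a band of $H'$ contains $[1-\tau,1+\tau]$, where $0<\tau\le1/2$, then $\zeta(1;H)\ge\tau-h^K$.
\end{enumerate}
\end{prop}

\begin{proof}
The matrix elements of $Z$ only join points of the same class. Hence $\one_\Sigma$ commutes with $H'+tW$ for $0\le t\le1$. The part of this operator in $\Sigma$ does not depend on $t$. Outside $\Sigma$ we have $|\ang p^\alpha(H_0(p)-E)^{-1}|\ll1$ for $E\in[1/4,4]$, so by a Neumann series the other part has no spectrum in $[1/4,4]$. Thus the spectral projections of $H'+tW$ for subsets of $[1/4,4]$ live in $\Sigma$ and do not depend on $t$.

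Recall that $\|U^*HU-(H'+W)\|\le h^K$. Part (a) follows from \eqref{eq:mono}. Part (b) holds because $U$ commutes with $\one_{\Omega_5}$ and $\|f(X)-f(X')\|\ll\|f\|_{C^2}\|X-X'\|$. For (c), pass along segments from $H'$ to $H'+W$ and then to $U^*HU$. Label the eigenvalues of the fibres continuously in $k$ and in the parameter. On the first segment an eigenvalue in $(1/4,4)$ does not move. On the second one, each eigenvalue moves by at most $h^K$.
\end{proof}

\section{Localised spectral measures}\label{sec:local}

An \emph{admissible cut-off at $p_0$} is a smooth real function $q$ which is supported in $\{|p-p_0|\le3r\}$, satisfies $|\partial^\nu q|\ll L^{C_\nu}$, and commutes with $Z$.

\begin{lem}\label{lem:partition}
There are $O(L^C)$ admissible cut-offs whose sum equals $1$ for $|p|\le2/c_0$.
\end{lem}

\begin{proof}
Cover $\{|p|\le4/c_0\}$ by $O(r^{-d})$ open balls of radius $r$. Let $\Sigma_i$ be the saturation of the $i$th ball, with the saturations of the previous ones removed. Let $q_i$ be the convolution of $\one_{\Sigma_i}$ with a standard mollifier supported in $\{|u|\le\eta/4\}$. The support condition follows from Lemma \ref{lem:class}. If $z_\theta(p)\ne0$ and $|u|\le\eta/4$, then the two points $p\pm h\theta/2-u$ are in the same class. Hence $q_i(p+h\theta/2)=q_i(p-h\theta/2)$, which means that $[q_i,Z]=0$.
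\end{proof}

For $a_j>0$, an admissible cut-off $q$ and $y\in\R^d$, we define the finite complex measure
\[
\mu_{j,q,y}(J)=h^d\Tr\big(e^{iy\cdot p/h}q\,\Pi_j\one_J(H')\big).
\]

\begin{prop}\label{prop:smooth}
Let $q$ be an admissible cut-off at $p_0\in\Omega_1$.
\begin{enumerate}
\item[(a)] The measure $\mu_{j,q,0}$ has a smooth density, whose $l$th derivative is $O(L^{C_l})$.
\item[(b)] If $y\ne0$ and $|\hat y\pm\hat p_0|\ge Lr$ for both signs, then $\mu_{j,q,y}$ has a density which is $O(L^{C_l}(h/|y|)^l)$ for every $l$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v$ be the gradient of $a_j|p|^\alpha$ at $p_0$. By cutting off the Taylor remainder at scale $r$, we find a real function $g$ on $\R^d$ which equals $a_j|p|^\alpha$ for $|p-p_0|\le3r$, and satisfies $|\nabla g-v|\ll r$ and $|\partial^\nu g|\ll L^{C_\nu}$ for $\nu\neq0$. Put $\tilde H=g+\eps Z$. The projection $\one_{\{q\ne0\}}\Pi_j$ commutes with $H'$ and $\tilde H$, and the two operators agree on its range. The Stieltjes transform of $\mu_{j,q,y}$ is therefore
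\[
F(z)=h^d\Tr\big(e^{iy\cdot p/h}q\,\Pi_j(\tilde H-z)^{-1}\big).
\]

Suppose that $\im z<0$, and that $w$ is a unit vector with
\begin{equation}\label{eq:w}
w\cdot\hat p_0\ge Lr/2,\qquad w\cdot y\ge0 .
\end{equation}
We claim that for all $l,l'\ge0$, uniformly in $z$,
\begin{equation}\label{eq:stieltjes}
|F^{(l)}(z)|\ll L^C(1+w\cdot y/h)^{-l'},\qquad C=C(l,l').
\end{equation}

Let $\partial$ be the derivation that acts on symbols as $w\cdot\nabla_p$. If all fibres are identified with $\ell^2(Z(\Theta);\C^m)$, it is the derivative $h^{-1}w\cdot\nabla_k$. The operators $\partial^\nu\tilde H$, $\nu\ge1$, are symmetric with norm $O(L^{C_\nu})$. Since $w\cdot v\gg Lr$, we also have $\partial\tilde H\ge r$. Put $P=l+l'+2$. For $X=\tilde H$ and $X=q\Pi_j$ define
\[
X_s=\sum_{\nu=0}^P\frac{(is\partial)^\nu X}{\nu!},\qquad\text{so that}\qquad\|(\partial_s-i\partial)X_s\|\ll L^Cs^P .
\]
The function $e_s=e^{iy\cdot(p+isw)/h}$ is annihilated by $\partial_s-i\partial$. There is $s_0=L^{-C}$ such that $\im\tilde H_s\ge sr/2$ for $0\le s\le s_0$. For these $s$ we have $\|(\tilde H_s-z)^{-1}\|\le(sr/2+|\im z|)^{-1}$. Consider
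\[
\Phi(s)=h^d\Tr X(s),\qquad X(s)=e_s\,(q\Pi_j)_s\,(\tilde H_s-z)^{-l-1}.
\]
By \eqref{eq:trace}, $\Tr\partial X(s)$ is the integral of a derivative of a smooth compactly supported function, so it vanishes. Hence $\Phi'(s)=h^d\Tr(\partial_s-i\partial)X(s)$. We apply the Leibniz rule and bound matrix elements by operator norms. This gives
\[
|\Phi'(s)|\ll L^Cs^{P-l-2}e^{-sw\cdot y/h},\qquad|\Phi(s_0)|\ll L^Ce^{-s_0w\cdot y/h}.
\]
Since $F^{(l)}(z)=l!\,\Phi(0)$, integration in $s$ proves \eqref{eq:stieltjes}. For $\im z>0$ the same proof applies if the first inequality in \eqref{eq:w} is replaced by $w\cdot\hat p_0\le-Lr/2$.

In case (a) we take $w=\pm\hat p_0$. In case (b) we take $w=(\hat y\pm\hat p_0)/|\hat y\pm\hat p_0|$, for which
\[
w\cdot\hat y=\pm w\cdot\hat p_0=|\hat y\pm\hat p_0|/2\ge Lr/2 .
\]
Thus \eqref{eq:stieltjes} holds in both half-planes, and the Stieltjes inversion formula finishes the proof.
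\end{proof}

We sum part (a) over $j$ and over those cut-offs of Lemma \ref{lem:partition} whose supports meet $\Sigma$. By Proposition \ref{prop:model} this gives the following.

\begin{cor}\label{cor:density}
On $[1/4,4]$ the measure $h^dN(\,\cdot\,;H')$ has a smooth density $u_h$, and $|u_h^{(l)}|\ll L^{C_l}$ for every $l$.
\end{cor}

\section*{\textsc{Part II : Applications to the spectrum of systems}}

\section{Asymptotics of the density of states}\label{sec:ids}

For a classical symbol $\bb$, let $\mathcal L$ be the set of all finite sums of the numbers $1$ and $\alpha-\beta_i$, repetitions and the empty sum being allowed. It is a discrete set.

\begin{thm}\label{thm:ids}
Let $\BA$ be a weakly split system of order $\alpha$ which satisfies Condition \ref{cond}, and let $\bb$ be classical. There are constants $C_\iota^\pm$, $C^\pm_{\log}$ such that, for every $K$,
\[
N^\pm(\rho^\alpha;\BA)=\sum_{\iota\in\mathcal L,\ \iota<d+K}C^\pm_\iota\rho^{d-\iota}+C_{\log}^\pm\log\rho+O(\rho^{-K})\qquad\text{as }\rho\to\infty .
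\]
\end{thm}

Replacing $\BA$ by $-\BA$ exchanges $N^+$ and $N^-$, so we only consider $N^+$. We begin with the smoothed expansion.

\begin{lem}\label{lem:weak}
There are functions $c_\iota(E)=c_\iota(1)E^{(d-\iota)/\alpha-1}$, $\iota\in\mathcal L$, with the following property. For every $K$ there is $P$ such that, for $f\in C_0^\infty(1/3,3)$,
\[
\Big|h^d\Tr f(H)-\sum_{\iota<K}h^\iota\int fc_\iota\de E\Big|\ll h^K\|f\|_{C^P}.
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:model}(a) and Corollary \ref{cor:density}, $N([1/3,3];H)\le h^{-d-1}$. Proposition \ref{prop:model}(b), applied with accuracy $K+1$, then allows us to replace $\Tr f(H)$ by $\Tr\chi_5f(H)$.

We use the Helffer--Sj\"ostrand formula $f(H)=\pi^{-1}\int\bar\partial\tilde f(z)(H-z)^{-1}\de^2z$. Here $\tilde f$ is a compactly supported extension of $f$ for which $\bar\partial\tilde f$ vanishes to high order on $\R$; see \cite[Chapter 8]{DS99}. Let $R=(h^\alpha\ba_0-z)^{-1}$ and $B=h^\alpha\Op(\bb)$. Since $\|BR\|\ll\eps^2/|\im z|$,
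\[
(H-z)^{-1}=\sum_{l<l_0}(-1)^lR(BR)^l+O\big(\eps^{2l_0}|\im z|^{-l_0-1}\big).
\]
With $p_i=p+h(\theta_1+\dots+\theta_i)$, the diagonal matrix element of $R(BR)^l$ at $p$ is
\[
\sum_{\theta_1+\dots+\theta_l=0}R(p_l)\,h^\alpha\bb_{\theta_l}\Big(\frac{p_l+p_{l-1}}{2h}\Big)R(p_{l-1})\cdots h^\alpha\bb_{\theta_1}\Big(\frac{p_1+p_0}{2h}\Big)R(p_0).
\]
The terms with some $|\theta_i|>h^{-1/2}$ contribute $O(h^\infty|\im z|^{-l-1})$. In the others, for $p\in\Omega_6$, we insert the homogeneous expansion of $\bb$ and expand in the variables $h\theta_i$ by Taylor's formula. We obtain an expansion in the powers $h^\iota$, $\iota\in\mathcal L$, whose coefficients and remainders grow at most polynomially in $|\im z|^{-1}$. Integration in $z$ and $p$ proves the estimate, with some distributions $c_\iota$.

Replacing $h$ by $th$, with $t$ close to $1$, and comparing coefficients, we find $\langle c_\iota,f(t^\alpha\,\cdot)\rangle=t^{\iota-d}\langle c_\iota,f\rangle$. Hence $c_\iota$ is homogeneous of degree $(d-\iota)/\alpha-1$.
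\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ids}]
Let $K>d+1$ be an integer, take $P$ from Lemma \ref{lem:weak}, and put $l=K(P+1)$. We construct $H'$ with accuracy $K+1$, and with $\kappa$ so small that $\|u_h\|_{C^l}\le h^{-1}$. By Proposition \ref{prop:model}(a),
\begin{equation}\label{eq:compare}
h^dN(J;H)=\int_Ju_h\de E+O(h^K)
\end{equation}
uniformly over intervals $J\subset[1/3,3]$. Put $v_h=u_h-\sum_{\iota<K}h^\iota c_\iota$. Then $\|v_h\|_{C^l}\ll h^{-1}$. By \eqref{eq:compare} and Lemma \ref{lem:weak}, also $|\int v_hf\de E|\ll h^K\|f\|_{C^P}$.

Let $\varphi\in C_0^\infty(\R)$ have integral $1$ and vanishing moments of orders $1,\dots,l-1$. Put $t=h^{1/(P+1)}$ and $\varphi_t=t^{-1}\varphi(\cdot/t)$. On $[1,2]$ we obtain
\[
|v_h|\le|v_h*\varphi_t|+|v_h-v_h*\varphi_t|\ll h^Kt^{-P-1}+t^lh^{-1}\ll h^{K-1}.
\]
We insert this in \eqref{eq:compare} and undo the scaling. It follows that the oscillation of the function
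\[
\lambda\mapsto N^+(\lambda;\BA)-\sum_{\iota<K}\int_1^\lambda c_\iota\de E
\]
on $[\rho^\alpha,2\rho^\alpha]$ is $O(\rho^{d+1-K})$. Summing over dyadic intervals, we see that this function converges to a constant at the same rate. The integrals are constants plus multiples of $\lambda^{(d-\iota)/\alpha}$, except for $\iota=d$, which gives the logarithm. As $K$ is arbitrary, the theorem follows.
\end{proof}

\section{Periodic systems --- The Bethe--Sommerfeld property}\label{sec:bs}

\begin{thm}\label{thm:bs}
Let $\BA$ be a periodic weakly split system of order $\alpha$, and let $\varsigma>0$. If $a_1>0$, then
\[
\zeta(\lambda;\BA)\ge\lambda^{1-\frac{d+1}{2\alpha}-\varsigma}
\]
for all sufficiently large $\lambda$. If $a_n<0$, the same bound holds for $\zeta(-\lambda;\BA)$.
\end{thm}

It suffices to prove the first statement. In this section $j$ runs over the indices with $a_j>0$, and the accuracy is $K=d+2$.

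\subsection{Fourier coefficients of the counting function}

For $y\in\Lambda$ put
\[
\mathcal F(y)=h^d\Tr\big(e^{iy\cdot p/h}\one_{(0,1]}(H')\big).
\]

\begin{lem}\label{lem:criterion}
Let $0<\tau\le1/2$. If no band of $H'$ contains $[1-\tau,1+\tau]$, then $|\mathcal F(y)|\ll L^C\tau$ for all $y\in\Lambda\setminus\{0\}$.
\end{lem}

\begin{proof}
On the connected set $\R^d\setminus\Theta$ the fibres $H'(k)$ are invertible, so the $i$th positive eigenvalue is a band function there. Let $\mathcal N(E;k)$ be the number of eigenvalues in $(0,E]$. By \eqref{eq:trace},
\[
\mathcal F(y)=(h/2\pi)^d\int_{\R^d/\Theta}e^{iy\cdot k}\mathcal N(1;k)\de k .
\]
The hypothesis implies that $\mathcal N(1-\tau;k)\le\mathcal N(1+\tau;k')$ for all $k,k'\notin\Theta$. Hence there is a constant $\mathcal N_0$ with
\[
|\mathcal N(1;k)-\mathcal N_0|\le\mathcal N(1+\tau;k)-\mathcal N(1-\tau;k).
\]
Constants do not contribute to $\mathcal F(y)$. Therefore $|\mathcal F(y)|\le h^dN([1-\tau,1+\tau];H')$, and we apply Corollary \ref{cor:density}.
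\end{proof}

A unit vector $\omega$ is \emph{non-resonant} if $|\hat\theta\cdot\omega|\ge L^2r=L^{-d-1}$ for all $\theta\in\tilde\Theta^Q\setminus\{0\}$. There are $O(L^d)$ such $\theta$. Every fixed open subset of the sphere therefore contains a non-resonant vector when $h$ is small.

Since $Z$ is almost scalar, on the range of $\Pi_j(p)$ we have
\begin{equation}\label{eq:gj}
H_0(p)+\eps z_0(p)=g_j(p)+h\eps M_j(p),\qquad g_j=a_j|p|^\alpha+\eps m_j^{-1}\tr(\Pi_jz_0),
\end{equation}
with $M_j$ tame and Hermitian. Let $\rho_j=a_j^{-1/\alpha}$. For any fixed $l$ and small $\kappa$, the boundary of $\{g_j\le1\}$ converges in $C^l$ to the sphere of radius $\rho_j$ as $h\to0$. In particular this set is strictly convex. Its support function
\[
\phi_j(y)=\max\{y\cdot p:g_j(p)\le1\}
\]
is positively homogeneous of degree one, and converges to $\rho_j$ in $C^{l-1}$ on the unit sphere.

\begin{prop}\label{prop:fourier}
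Let $\omega$ be non-resonant, and let $y\in\Lambda$ satisfy $0<|y|\le\eps^{-1/4}$ and $|\hat y-\omega|\le r$. Then, uniformly in $y$ and $\omega$,
\[
\mathcal F(y)=\Big(\frac h{|y|}\Big)^{\frac{d+1}2}\Big(\sum_j\sum_\pm A_j\,e^{\pm i\left(\phi_j(\pm y)/h-\pi(d+1)/4\right)}+o(1)\Big),
\]
where $A_j=m_j(2\pi)^{-d}(2\pi\rho_j)^{(d-1)/2}$.
\end{prop}

\begin{proof}
Write $\sigma=h/|y|$.

\emph{Step 1: the main term.} Define $\mathcal F''(y)$ like $\mathcal F(y)$, with the multiplier $H''=\sum g_j\Pi_j$ in place of $H'$; this last sum is over all indices. Then
\[
\mathcal F''(y)=(2\pi)^{-d}\sum_jm_j\int_{\{g_j\le1\}}e^{iy\cdot p/h}\de p .
\]
For a smooth convex body with positive curvature and support function $\phi$, the integral of $e^{ix\cdot p}$ equals
\[
(2\pi)^{\frac{d-1}2}|x|^{-\frac{d+1}2}\sum_\pm\varkappa_\pm^{-1/2}e^{\pm i(\phi(\pm x)-\pi(d+1)/4)}+O\big(|x|^{-\frac{d+3}2}\big).
\]
Here $\varkappa_\pm$ is the Gauss curvature at the point with normal $\pm\hat x$. The estimate is uniform for bodies close to a ball in $C^l$, with $l$ large \cite[\S7.7]{Hor}. Thus $\mathcal F''(y)$ has the required form. It remains to prove that $\mathcal F(y)-\mathcal F''(y)=o(\sigma^{(d+1)/2})$.

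\emph{Step 2: localisation.} Fix $j$. Let $q^\pm(p)=\chi((p\mp\rho_j\omega)/(Lr))$, where $\chi\in C_0^\infty$ is real and equals $1$ on the ball of radius $3\rho_j$. Near the supports of $q^\pm$ we have $|\hat\theta\cdot p|>\eta$ for all $\theta\in\tilde\Theta^Q\setminus\{0\}$. So $Z$ acts there as the multiplier $z_0$, and $q^\pm$ commute with $Z$.

We multiply the cut-offs of Lemma \ref{lem:partition} by $1-q^+-q^-$. Let $q$ be one of the resulting admissible cut-offs, at a point $p_0$. If $||p_0|-\rho_j|\le4r$ and $q\not\equiv0$, then $|\hat y\pm\hat p_0|\ge Lr$, and Proposition \ref{prop:smooth}(b) gives
\[
|\mu_{j,q,y}((0,1])|\ll L^C\sigma^{d+1}.
\]
If $||p_0|-\rho_j|>4r$, then $a_j|p|^\alpha-1$ has constant sign on the support of $q$, and its modulus exceeds $\|\eps Z\|$. In this case $q\Pi_j\one_{(0,1]}(H')$ is $q\Pi_j$ or $0$, and the same bound follows by integration by parts. For the same reason, the region not covered by the partition contributes nothing.

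All this applies equally to $H''$. Up to $O(L^C\sigma^{d+1})$, the difference $\mathcal F(y)-\mathcal F''(y)$ is therefore $(2\pi)^{-d}$ times the sum over $j$ and $\pm$ of
\[
I=\int e^{iy\cdot p/h}q^\pm\Big(\tr\one_{(-\infty,1]}(g_j+h\eps M_j)-m_j\one_{\{g_j\le1\}}\Big)\de p .
\]
Here $M_j$ is written as an $m_j\times m_j$ matrix in a smooth local orthonormal frame of the range of $\Pi_j$.

\emph{Step 3: the matrix correction.} The eigenvalues of $M_j$ need not be smooth, but $I$ only involves a symmetric function of them. Write $p=t\hat y+p_\perp$ with $p_\perp\perp y$, and replace $t$ by the variable $u$ defined by $g_j(p)=1+h\sqrt\eps\,u$. The eigenvalues of $g_j+h\eps M_j-1$ have the same signs as those of
\[
u+\sqrt\eps\,M_j(u,p_\perp).
\]
For $|u|\le1$ each of these increases with slope at least $1/2$, and has one zero $u_i(p_\perp)=O(\eps^{1/4})$. For $|u|>1$ the integrand of $I$ vanishes. Therefore
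\[
I=h\sqrt\eps\int e^{it(0,p_\perp)/\sigma}\mathcal A(p_\perp)\de p_\perp,\qquad\mathcal A=\sum_{i=1}^{m_j}\Phi(u_i,p_\perp),
\]
where $\Phi(0,p_\perp)=0$ and
\[
\partial_u\Phi=e^{i(t(u,p_\perp)-t(0,p_\perp))/\sigma}\,q^\pm\,\frac{|\partial_ut|}{h\sqrt\eps}.
\]
Every $u$-derivative of $t$ carries a factor $h\sqrt\eps\le\sigma$. Hence each derivative of $\Phi$ and $M_j$ is $O(L^C)$ for $|u|\le1$.

We replace $\Phi$ and $M_j$ by their Taylor polynomials in $u$ at $0$, of a large fixed degree. Since $u_i=O(\eps^{1/4})$, this changes the $u_i$ and $\mathcal A$ by $O(h^d)$. Now $\Delta=\det(u+\sqrt\eps M_j)$ is a polynomial in $u$, and $|\sqrt\eps M_j|\le1/2$ on the complex disc $|u|\le1$. By the argument principle, $\Delta$ has exactly $m_j$ zeros in this disc. They are the $u_i$, because the order of a zero of $\Delta$ is at least the dimension of the kernel. Thus the modified amplitude is
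\[
\mathcal A=\frac1{2\pi i}\oint_{|u|=1}\Phi\,\frac{\partial_u\Delta}\Delta\de u .
\]
It is smooth and compactly supported in $p_\perp$, and each of its derivatives is $O(L^C)$. The phase $t(0,p_\perp)$ is close in $C^l$ to $\pm(\rho_j^2-|p_\perp|^2)^{1/2}$. Since $h^d\le\sigma^{(d-1)/2}$, the method of stationary phase gives
\[
|I|\ll h\sqrt\eps\,L^C\sigma^{(d-1)/2}=|y|\sqrt\eps\,L^C\sigma^{(d+1)/2}=o(\sigma^{(d+1)/2}).\qedhere
\]
\end{proof}

\subsection{Choice of the period}

We must prevent the terms in Proposition \ref{prop:fourier} from cancelling. For one unperturbed sphere this is done by finite differences in \cite{PS01}. The next lemma adapts that idea to several perturbed spheres.

\begin{lem}\label{lem:period}
Let $P\ge2$ be even, and let $\kappa$ be small in terms of $P$. There is $c>0$ such that, for all small $h$, there are a non-resonant $\omega$ and $y\in\Lambda$ with $|y|\asymp h^{-1/(P-1)}$, $|\hat y-\omega|\le r$ and
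\[
\dist\big((\phi_1(y)+\phi_j(-y))/h,\ 2\pi\Z\big)\ge c\qquad\text{for all } j .
\]
\end{lem}

\begin{proof}
Fix $y_1\in\Lambda\setminus\{0\}$. The even Taylor coefficients of $\sqrt{1+t^2}$ are non-zero. Hence $D(\omega)=\partial_t^P|\omega+ty_1|\big|_{t=0}$ is non-zero for unit vectors $\omega\perp y_1$, and stays away from zero on an open subset of the sphere. Choose a non-resonant $\omega$ in that subset. Let $T$ be a large constant, and let $y_0\in\Lambda$ be a point closest to $(T/h)^{1/(P-1)}\omega$. For $0\le t\le nP$ the vectors $y_0+ty_1$ have the required length and direction. Put
\[
f_j(t)=\big(\phi_1(y_0+ty_1)+\phi_j(-y_0-ty_1)\big)/h .
\]
By homogeneity, $f_j^{(P)}(t)=T^{-1}\big((\rho_1+\rho_j)D(\omega)+o(1)\big)$.

Suppose that for each integer $t\in[0,nP]$ some $f_j(t)$ is within $c$ of $2\pi\Z$. Then the same $j$ serves for $P+1$ integers $t_0<\dots<t_P$. Multiply the divided difference of $f_j$ at these points by $\mathcal V=\prod_{i<i'}(t_{i'}-t_i)$. The result is a combination of the $f_j(t_i)$ with bounded integer coefficients, so it is within $O(c)$ of $2\pi\Z$. It also equals $\mathcal Vf_j^{(P)}(t)/P!$ for some $t$. For a suitable $T$, its modulus is therefore at most $1$ and bounded away from zero. This is a contradiction if $c$ is small.
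\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bs}]
Take an even $P$ with $1/(P-1)<\delta/4$, and let $y$ be given by Lemma \ref{lem:period}. Proposition \ref{prop:fourier} applies to $ly$ for each fixed $l\in\N$. Its main sum has the same modulus as
\[
S_l=\sum_jA_jz_j^l+e^{i\pi(d+1)/2}\sum_jA_jw_j^l,
\]
where $z_j=e^{i(\phi_j(y)-\phi_1(y))/h}$ and $w_j=e^{-i(\phi_1(y)+\phi_j(-y))/h}$. Here $z_1=1$ and $|1-w_j|\gg1$.

For $|z|=1$ consider the sum $\sum_{l=1}^{l_0}(1-l/l_0)z^l$. It equals $(l_0-1)/2$ at $z=1$. Its real part is at least $-1/2$, because the Fej\'er kernel is non-negative. Its modulus is at most $2/|1-z|$, by Abel summation. Consequently
\[
\re\sum_{l=1}^{l_0}(1-l/l_0)S_l\ge A_1(l_0-1)/2-O(1),
\]
uniformly in $l_0$ and $h$. For a large fixed $l_0$ there is thus $l\le l_0$ with $|S_l|\ge A_1/2$, and then
\[
|\mathcal F(ly)|\gg h^{\frac{d+1}2\cdot\frac P{P-1}}.
\]

Let $0<\varsigma'<\min(1,\alpha\varsigma)$ and $\tau=h^{(d+1)/2+\varsigma'}$. If $P$ is large and $\kappa$ is small, the last estimate is incompatible with $|\mathcal F(ly)|\ll L^C\tau$. By Lemma \ref{lem:criterion}, a band of $H'$ contains $[1-\tau,1+\tau]$. Proposition \ref{prop:model}(c) gives $\zeta(\lambda;\BA)=\lambda\zeta(1;H)\ge\lambda\tau/2$, which proves the theorem.
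\end{proof}

\section{Dirac operators and the critical order}\label{sec:dirac}

\subsection{Weakly split Dirac operators}

\begin{proof}[Proof of Theorems \ref{thm:diracbs} and \ref{thm:diracids}]
The operator $\BA_{d,M}+\BB$ is a system of order $1$ with $a_1=1$, $a_2=-1$ and $\Pi_{1,2}=(\Id\pm\gamma\cdot\hat\xi)/2$. Let $b_{\Id},b_\Gamma,b_j$ be the real symbols of the scalar operators in \eqref{eq:pert}. If $\BB'=0$, the anticommutation relations show that the only eigenvalues of the full symbol are
\[
b_{\Id}\pm\Big((M+b_\Gamma)^2+\sum_j(\xi_j+b_j)^2\Big)^{1/2}.
\]
Each cluster is then a single point. Adding $\BB'$ increases its diameter by at most a constant times a negative power of $|\xi|$. The system is therefore weakly split, and Theorems \ref{thm:ids} and \ref{thm:bs} apply.
\end{proof}

\subsection{Counterexamples at the critical order}

A constant magnetic field has no periodic vector potential. However, a direct sum of such fields can have a periodic \emph{matrix} potential. A related construction gives the $\mathrm{SU}(2)$ cocycles of non-zero degree studied by Fr\k{a}czek \cite{Fra00}.

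\begin{lem}\label{lem:landau}
Let $(d,\mu)=(2,2)$, or let $d\ge6$ be even and $\mu=2^{d/2-1}$. There are smooth $\Z^d$-periodic Hermitian $\mu\times\mu$ matrix functions $V_1,\dots,V_d$ such that
\[
\BL_d=\sum_{l=1}^d(-i\partial_l+V_l(x))^2
\]
is conjugate, by a smooth unitary matrix function, to a direct sum of $\mu$ Landau Hamiltonians, and has spectrum in $\{2\pi,4\pi,6\pi,\dots\}$. For $d=2$ the two fields are $\pm2\pi$.
\end{lem}

\begin{proof}
Let $s=d/2$. We first find vectors $b^1,\dots,b^s\in\Z^\mu$ without zero entries, such that the entries of the coordinatewise product of any non-empty subfamily add up to zero. For $s=1$ take $(1,-1)$. For $s=3$ take
\[
b^1=(6,-1,-2,-3),\qquad b^2=(-1,6,-3,-2),\qquad b^3=(1,-1,-7,7).
\]
The four products are $(-6,-6,6,6)$, $(6,1,14,-21)$, $(-1,-6,21,-14)$ and $(-6,6,-42,42)$. To pass from $s$ to $s+1$, replace each $b^l$ by $(b^l,b^l)$ and add the vector $(1,\dots,1,-1,\dots,-1)$.

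On the torus $\R^d/\Z^d$ let $e_l=\mathrm dx_{2l-1}\wedge\mathrm dx_{2l}$. For $1\le\nu\le\mu$ let $E_\nu$ be a Hermitian line bundle with a connection whose magnetic field is $2\pi\sum_lb^l_\nu e_l$. Since $e_l^2=0$, the Chern character of $E=\bigoplus E_\nu$ is
\[
\sum_{\nu=1}^\mu\prod_{l=1}^s(1+b^l_\nu e_l)=\mu .
\]
The cohomology of the torus has no torsion, so the Chern character is injective on its $K$-theory \cite{AH61}. Hence $E$ is stably trivial. A stably trivial complex bundle of rank $\mu$ over a complex of dimension at most $2\mu$ is trivial \cite[Chapter 9]{Hus94}. So $E$ has a smooth global orthonormal frame.

In this frame the covariant derivatives are $-i\partial_l+V_l$, with periodic $V_l$. Over $\R^d$ we may instead use a frame adapted to the $E_\nu$. In such a frame $\BL_d$ is a direct sum of Landau Hamiltonians. Their eigenvalues are $2\pi\sum_l|b^l_\nu|(2n_l+1)$, where the $n_l$ are non-negative integers.
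\end{proof}

We shall use that real powers of a strictly positive, uniformly elliptic differential system with smooth periodic coefficients are classical periodic pseudo-differential operators, whose principal symbols are the corresponding powers \cite{See67,KT73}.

\begin{thm}\label{thm:sharp}
For every $\alpha>0$ there is a periodic system of order $\alpha$ with $d=m=2$, whose clusters have diameter $O(|\xi|^{\alpha-1})$ and whose symbol $\bb$ is classical, for which the conclusions of Theorems \ref{thm:ids} and \ref{thm:bs} both fail.
\end{thm}

\begin{proof}
Take $\BL_2^{\alpha/2}$. For $|\xi|\ge1$ its symbol is $|\xi|^\alpha\Id$ plus a classical symbol of order $\alpha-1$. Its spectrum is a discrete set. The density of states is the mean of the trace of the spectral kernel on the diagonal, so it is not changed by conjugation with a unitary matrix function. It therefore jumps by $2$ at each Landau level.
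\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Choose a basis in which $\Gamma=\diag(\Id_{m/2},-\Id_{m/2})$. With $E(\xi)=(1+|\xi|^2)^{1/2}$, the Foldy--Wouthuysen multiplier
\[
U=\frac{E+1+\Gamma\,\gamma\cdot\xi}{\sqrt{2E(E+1)}}
\]
is unitary and classical of order $0$, and $U\BA_{d,1}U^*=E\Gamma$. In case (2) let $\BL=\BL_d$. In case (1) let $\BL$ be the direct sum of $m/4$ copies of $\BL_2-\partial_3^2-\dots-\partial_d^2$. In both cases $\BL$ acts on functions with values in $\C^{m/2}$, and $\BL^{1/2}-E$ has order $0$. Hence
\[
\BA=U^*\big(\BL^{1/2}\oplus(-\BL^{1/2})\big)U
\]
differs from $\BA_{d,M}$ by a symmetric, classical, periodic operator of order $0$. This proves (2).

In case (1), separation of variables gives
\[
N^+(\sqrt t;\BA)=c\sum_{l\ge0}(t-t_l)_+^{d/2-1},\qquad t_l=2\pi(2l+1),\quad c>0 .
\]
For $\varphi\in C_0^\infty(-1,1)$ put $I_l=\int N^+(\sqrt{t_l+t};\BA)\,\varphi^{(d+1)}(t)\de t$. Suppose that $N^+$ agrees up to $o(1)$ with a finite combination of functions $\lambda^a\log^q\lambda$. Since $N^+=O(\lambda^d)$, all the exponents satisfy $a\le d$. Integration by parts then shows that $I_l\to0$ as $l\to\infty$. On the other hand, integrating by parts in the terms with index less than $l$ gives
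\[
I_l=c\int t_+^{d/2-1}\varphi^{(d+1)}(t)\de t+O(\|\varphi\|_{L^1}),
\]
uniformly in $l$ and $\varphi$. The derivative of order $d+1$ of $t_+^{d/2-1}$ would therefore be a bounded function near $0$, which is false.
\end{proof}

\end{document}
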